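# The line-tension limit for three-dimensional dislocations without diluteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** The line-tension energy of dislocations has been derived from three-dimensional elasticity only for dilute networks, made of long, well-separated segments. We prove compactness and Γ-convergence for networks of arbitrary geometry, in linear and in geometrically nonlinear anisotropic elasticity. Diluteness is replaced by the condition that the total length, and in the core cut-off model also the rescaled core volume, is at most $\varepsilon^{-o(1)}$, where $\varepsilon$ is the core radius. This holds automatically when the usual core energy is included. For the mollified models we show that the condition cannot be weakened to any power bound.

## 1. Introduction

### 1.1 Previous results

Conti, Garroni and Ortiz [7] proved that the linear elastic energy of a dislocation network in $\mathbb R^3$, divided by $|\log\varepsilon|$, Γ-converges to a relaxed line-tension energy. This was extended to nonlinear elasticity by Garroni, Marziani and Scala [13], to energies of mixed growth by Conti, Garroni and Marziani [4], and to a lattice model in [8].

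All these results assume *diluteness*. The network must consist of segments of length at least $h_\varepsilon$. Disjoint segments must be at distance at least $\alpha_\varepsilon h_\varepsilon$, and angles must be at least $\alpha_\varepsilon$, where $|\log(\alpha_\varepsilon h_\varepsilon)|\ll|\log\varepsilon|$. This excludes narrow dipoles, small loops, tangles and dense walls.

Separation assumptions have been removed for point dislocations in the plane (De Luca–Garroni–Ponsiglione [10], Ginster [15]). They are also unnecessary for lines confined to one slip plane (Conti–Garroni–Müller [6]). In three dimensions, compactness and the sharp lower bound without diluteness are posed as an open problem in the introductions of [13] and [4]. As explained in [4], the slicing method used for Ginzburg–Landau vortices [1] does not apply directly: the energy is anisotropic, it does not control rotations, and the line tension relaxes. We solve this problem for the continuum models below.

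### 1.2 The models

Let $\Omega\subset\mathbb R^3$ be a bounded, simply connected Lipschitz domain. Let $\mathcal B\subset\mathbb R^3$ be a lattice of rank three whose nonzero vectors have length at least $1$. We let $\varepsilon\to0$ along a sequence and put $L=|\log\varepsilon|$. The operators div and curl act on rows, and $F^s$ is the symmetric part of $F$.

A *chain* is a finite measure $\mu=\theta\otimes\tau\,\mathcal H^1\llcorner\gamma$, where $\gamma$ is 1-rectifiable with unit tangent $\tau$ and $\theta:\gamma\to\mathcal B\setminus\{0\}$. It is *closed* in $U$ if $\operatorname{div}\mu=0$ in $U$. We write $\mathcal M(U)$ for the closed chains in $U$.

Fix the following data.

- A mollifier $0\le\varphi\in C_c^\infty(B_1)$ of integral one, with $\varphi_\varepsilon=\varepsilon^{-3}\varphi(\cdot/\varepsilon)$.
- A quadratic form $w(F)=w(F^s)$ that is positive definite on symmetric matrices.
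- A continuous function $W$, of class $C^2$ near $SO(3)$, that is comparable to $\min\{D^2,D^{q_0}\}$, where $D=\operatorname{dist}(\cdot,SO(3))$.

A *configuration* is a pair $(\mu,\beta)\in\mathcal M(\mathbb R^3)\times L^1(\Omega;\mathbb R^{3\times3})$ satisfying the constraint of one of the following models. Here $Z=\{x:\operatorname{dist}(x,\operatorname{supp}\mu)<\varepsilon\}$.

| Model | Constraint in $\Omega$ | Energy $E_\varepsilon$ |
|---|---|---|
| (a) linear, mollified | $\operatorname{curl}\beta=\mu*\varphi_\varepsilon$ | $L^{-1}\int_\Omega w(\beta)$ |
| (b) linear, core cut-off | $\operatorname{curl}\beta=\mu$ | $L^{-1}\int_{\Omega\setminus Z}w(\beta)$ |
| (c) nonlinear, $q_0=2$ | $\operatorname{curl}\beta=\varepsilon\mu*\varphi_\varepsilon$ | $(\varepsilon^2L)^{-1}\int_\Omega W(\beta)$ |
| (d) nonlinear, $1<q_0<2$ | $\operatorname{curl}\beta=\varepsilon\mu$ | $(\varepsilon^2L)^{-1}\int_\Omega W(\beta)$ |

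We write $E_\varepsilon(U)$ for the energy in $U\subset\Omega$. The *strain* $e_\varepsilon$ is $\beta^s$ in (a) and $\beta^s1_{\Omega\setminus Z}$ in (b). In (c) and (d) it is
$$e_\varepsilon=\frac{\beta^T\beta-I}{2\varepsilon}\,1_{\{D(\beta)\le1\}}.$$
Put $m_\varepsilon=|\mu|(\Omega)$ in (a), (c), (d), and $m_\varepsilon=|\mu|(\Omega)+\varepsilon^{-2}|Z\cap\Omega|$ in (b).

We say that $(\mu_\varepsilon,\beta_\varepsilon)\to(\mu,u,R)\in\mathcal M(\Omega)\times H^1(\Omega;\mathbb R^3)\times SO(3)$ if
$$\mu_\varepsilon\to\mu\ \text{ in }\mathcal D'(\Omega),\qquad L^{-1/2}e_\varepsilon\rightharpoonup(\nabla u)^s\ \text{ in }L^2(\Omega),$$
and, in (c) and (d), $\beta_\varepsilon\to R$ in $L^1_{\rm loc}(\Omega)$. In (a) and (b) we always take $R=I$.

Let $w_R=w$ in (a), (b), and $w_R(F)=\frac12\nabla^2W(R)[RF,RF]$ in (c), (d). This form depends only on $F^s$ and is positive definite in $F^s$. Consider the $w_R$-equilibrium field of a straight dislocation with direction $t$ and Burgers vector $R^Tb$. Its energy in a coaxial hollow cylinder of height $h$ and radii $\rho_1<\rho_2$ is
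$$\psi_R(b,t)\,h\log(\rho_2/\rho_1).$$
The function $\psi_R$ is continuous, quadratic in $b$, and comparable to $|b|^2$ [7].

Let $\psi_R^{\rm rel}(b,t)$ be the infimum of $\int\psi_R(\theta,\tau)\,d\mathcal H^1$ over chains in $\mathcal M(B_{1/2})$ that agree with $b\otimes t\,\mathcal H^1\llcorner\mathbb Rt$ near $\partial B_{1/2}$. Set
$$\Psi_R(\mu;U)=\int_{\gamma\cap U}\psi_R^{\rm rel}(\theta,\tau)\,d\mathcal H^1,\qquad E_0(\mu,u,R)=\int_\Omega w_R(\nabla u)+\Psi_R(\mu;\Omega).$$

### 1.3 Results

Our hypothesis is
$$\varepsilon^\kappa m_\varepsilon\to0\quad\text{for every }\kappa>0.\tag{H}$$

**Theorem 1.** *In each of the models (a)–(d) the following hold.*

1. *Every sequence of configurations satisfying (H) and $\sup E_\varepsilon<\infty$ has a convergent subsequence.*
2. *If $(\mu_\varepsilon,\beta_\varepsilon)\to(\mu,u,R)$ and (H) holds, then $\liminf E_\varepsilon\ge E_0(\mu,u,R)$.*
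3. *Every $(\mu,u,R)$ is a limit of configurations with $\sup m_\varepsilon<\infty$ and $E_\varepsilon\to E_0(\mu,u,R)$.*

*In particular, the energies with core term $E_\varepsilon+m_\varepsilon/L$, defined on all configurations, are equicoercive and Γ-converge to $E_0$.*

Parts 1 and 2 are new. Part 3 is essentially known [7, 13, 4]. In (a), (c), (d), condition (H) is also automatic when $\mu_\varepsilon$ converges weakly-$*$ as finite measures. For that topology, Γ-convergence therefore needs neither a core term nor a constraint.

For convergence in distributions, the next theorem shows that some bound on the length is needed, and that (H) is the right one.

**Theorem 2.** *In models (a) and (c), for every $a\in(0,1)$ and $\mu\in\mathcal M(\Omega)$ there are configurations converging to $(\mu,0,I)$ with*
$$m_\varepsilon\le\varepsilon^{-2a},\qquad\limsup E_\varepsilon\le(1-a)E_0(\mu,0,I).$$

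### 1.4 Method

We start from an idea used by Garroni and Vermicelli [14, Lemma 3.7] to homogenize line energies; see also [5]. One regards a network as a closed lattice-valued current, slices it along a well-chosen surface, and reconnects the slice cheaply. We use this operation to replace an arbitrary network by a competitor for $\Psi_R$.

Two further steps make this possible. First, a discrete Cesàro–Volterra inequality shows that the concave mass $\int|\theta|^{2/3}$ contracts under coarse graining, up to an elastic error (Section 5). This gives a nearby network of bounded length. Second, the Jones–Okikiolu theorem shows that this network is straight at most scales, outside a small set (Section 6). As in [6], we then select one good scale.

## 2. Notation and quoted results

A *polyhedral* chain is a finite sum of segments with constant multiplicities. We use
$$\mathbf M_{2/3}(\nu)=\int_\gamma|\theta|^{2/3}d\mathcal H^1,\qquad\mathbf F(\nu)=\inf\{|P|(\mathbb R^3):\operatorname{curl}P=\nu\},$$
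where $P$ ranges over matrix-valued measures. Both $\mathbf M_{2/3}$ and $\mathbf F^{2/3}$ are subadditive, and $\mathcal H^1(\gamma)\le\mathbf M_{2/3}(\nu)\le|\nu|(\mathbb R^3)$. If $\nu$ is closed and supported in a ball of radius $d$, coning gives $\mathbf F(\nu)\le Cd|\nu|(\mathbb R^3)$.

The *content* $\mathcal H^1_\infty(X)$ is the infimum of $\sum r_i$ over covers of $X$ by open balls of radii $r_i$. Cubes are closed, and $cQ$ denotes the concentric dilate of a cube or ball $Q$.

We use the following known results.

**(K1)** [5, Lemmas 2.3, 3.2 and Theorems 2.4, 2.5, 3.1]. Let $V$ be a bounded Lipschitz open set.

- Each $\mu\in\mathcal M(V)$ extends to a chain in $\mathcal M(\mathbb R^3)$ of mass at most $C|\mu|(V)$.
- Bounded sequences in $\mathcal M(V)$ have weak-$*$ limit points in $\mathcal M(V)$.
- $\Psi_R(\cdot\,;V)$ is weak-$*$ lower semicontinuous. Moreover $c|b|\le\psi_R^{\rm rel}\le C|b|$ and $\psi^{\rm rel}_R\le\psi_R$.
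- Each $\mu\in\mathcal M(\mathbb R^3)$ is a sum of closed Lipschitz loops $\gamma_i$ with constant multiplicities $b_i\in\mathcal B$, and $\sum|b_i|\mathcal H^1(\gamma_i)\le C|\mu|(\mathbb R^3)$.

**(K2)** [5, Theorems 2.1, 3.1], [7]. Each $\mu\in\mathcal M(\Omega)$ is the weak-$*$ limit in $\Omega$ of polyhedral $\mu_k\in\mathcal M(\mathbb R^3)$ with $\limsup\int_{\gamma_k\cap\overline\Omega}\psi_R\,d\mathcal H^1\le\Psi_R(\mu;\Omega)$.

**(K3)** [7], [4, Theorem 2.2, Lemma 2.4]. There is a $(-2)$-homogeneous kernel $\mathsf N$, smooth away from $0$, with $\operatorname{curl}(\mathsf N*\nu)=\nu$ for divergence-free finite measures $\nu$. Applied to a straight dislocation, it gives the $w_R$-equilibrium field.

**(K4)** [7], as restated in [13, Lemma 3.3]. For each $\eta\in(0,1)$ there is $\lambda_0$ with the following property. Let $T$ be a hollow cylinder with direction $t$, radii $\rho_2\ge\lambda_0\rho_1$, and height $h\ge\rho_2/\eta$. If $H$ is curl-free in $T$ with circulation $R^Tb$, where $b\in\mathbb R^3$, then
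$$\int_Tw_R(H)\ge(1-C\eta)\,\psi_R(b,t)\,h\log(\rho_2/\rho_1).$$

**(K5)** Let $B$ be a ball and $1<q<\infty$. The following hold with scale-invariant constants.

- [12, 9] For $v\in W^{1,q}(B;\mathbb R^3)$ there is a rotation $R'$ with $\|\nabla v-R'\|_q\le C\|D(\nabla v)\|_q$.
- [2] For $v\in GSBD^q(B)$ with jump set $J_v$, there is $v'\in W^{1,q}$ with $\|(\nabla v')^s\|_q\le C\|(\nabla v)^s\|_q$ that equals $v$ outside a set of volume at most $C\mathcal H^2(J_v)^{3/2}$.

**(K6)** [18, 19]. Let $\Gamma\subset\mathbb R^3$ be compact and connected. In any translate of the dyadic grid, consider the cubes $Q$, of side $r_Q$, for which $\Gamma\cap3Q$ does not lie within distance $\delta r_Q$ of a line. Their side lengths sum to at most $C\delta^{-2}\mathcal H^1(\Gamma)$.

**(K7)** [16]. For a divergence-free measure $\nu$ in a ball $B$, the averaged Poincaré operator gives $Y$ with $\operatorname{curl}Y=\nu$ and $|Y(x)|\le C\int_B|x-y|^{-2}d|\nu|(y)$.

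We record two elementary facts. The field $k_\rho(x)=x\int_1^\infty\varphi_\rho(tx)t^2dt$ has divergence $\delta_0-\varphi_\rho$. For closed $\mu$, define $H_\rho\mu(x)=\int d\mu(y)\times k_\rho(x-y)$, row by row. Then
$$\operatorname{curl}H_\rho\mu=\mu-\mu*\varphi_\rho,\qquad|H_\rho\mu(x)|\le C\int_{B_\rho(x)}|x-y|^{-2}d|\mu|(y).\tag{1}$$
Also, if the $r_j$ form a geometric progression with ratio at least $2$ or at most $1/2$, summing under the integral gives
$$\sum_j\frac1{r_j}\int_{\{|e|>a/r_j\}}|e|\le\frac2a\int|e|^2.\tag{2}$$

## 3. Slicing and reconnecting

Let $\mu\in\mathcal M(\mathbb R^3)$ and let $T$ be an oriented triangle or square. For a.e. $x$, the flux $\mu(x+T)$ is a finite signed sum of multiplicities, so it lies in $\mathcal B$. By the coarea formula,
$$\int_{\mathbb R^3}|\mu(x+T)|^pdx\le\mathcal H^2(T)\int_\gamma|\theta|^pd\mathcal H^1\qquad(0<p\le1).\tag{3}$$

We use the grid deformation of Federer and Fleming [11], in the dual form of [1]. Take a generic grid of cubes of side $h$. Let $\Pi\mu$ be the chain that joins the centres of the two cells adjacent to each face $f$ with multiplicity $\mu(f)$. It is closed and polyhedral, and
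$$\mathbf F(\mu-\Pi\mu)\le Ch|\mu|(\mathbb R^3)+Ch^2\sum_{x\in\gamma\cap\text{faces}}|\theta(x)|.\tag{4}$$
To see this, join each crossing point in a cell to the centre of its face, and then to the centre of the cell. This gives a chain with the same boundary as the part of $\mu$ in that cell, and we fill the difference by a cone. The segments inside faces cancel between neighbouring cells.

Averaged over translations of the grid, the right side of (4) is at most $Ch|\mu|(\mathbb R^3)$.

The next estimate is a version of the dyadic estimate in branched transport [21].

**Lemma 3.** *If $\nu\in\mathcal M(\mathbb R^3)$ is supported in a ball of radius $d$, then*
$$\mathbf F(\nu)^{2/3}\le Cd^{1/3}\mathbf M_{2/3}(\nu).$$

*Proof.* Take nested grids of sides $h_k=2^{-k}d$, $k\ge0$, with a common uniform random translation. Let $\nu_k$ be the corresponding chains $\Pi\nu$. By (4), $\mathbf F(\nu-\nu_k)\to0$ almost surely.

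The deformation of $\nu_{k+1}$ on the grid of side $h_k$ is $\nu_k$. So (4) gives $\mathbf F(\nu_{k+1}-\nu_k)\le Ch_{k+1}|\nu_{k+1}|(\mathbb R^3)$. Filling $\nu_0$ by a cone, we obtain
$$\mathbf F(\nu)^{2/3}\le C\sum_k\Big(h_k^2\sum_{f\text{ of side }h_k}|\nu(f)|\Big)^{2/3}\le C\sum_kh_k^{1/3}\mathbf M_{2/3}(\nu_k).$$
By (3), the mean of $\mathbf M_{2/3}(\nu_k)$ is at most $3\mathbf M_{2/3}(\nu)$. Take expectations. ∎

The next lemma lets us discard a set of small content, however much mass it carries.

**Lemma 4.** *Let $\nu$ be a polyhedral chain that is closed in an open set $U$. Let $X$ be compact with $\mathcal H^1_\infty(X)<\omega<\frac12$, and let $\operatorname{dist}(V,\mathbb R^3\setminus U)>2\sqrt\omega$. Then there is a polyhedral chain $\tilde\nu$, with $\tilde\nu-\nu$ closed, such that*
$$\Psi_R(\tilde\nu;V)\le\Big(1+\frac C{|\log\omega|}\Big)\Psi_R(\nu;U\setminus X),$$
$$\mathbf F(\tilde\nu-\nu)\le C\omega^{1/4}\big(\mathbf M_{2/3}(\nu)+\Psi_R(\nu;U\setminus X)\big)^{3/2}.$$

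*Proof.* We choose the slicing surfaces by the ball growth of Jerrard [17] and Sandier [20]. Cover $X$ by finitely many closed balls of total radius less than $\omega$. Let the radii grow according to $\dot r=r$. Whenever two balls meet, including initially, replace them by one ball that contains both and whose radius is the sum of their radii. Up to time $t_*=\frac12|\log\omega|$ the total radius is at most $\sqrt\omega$.

The annuli swept out are disjoint and avoid $X$. Let $n(B)$ be the sum of $|\theta|$ over the points where $\nu$ meets $\partial B$. The coarea formula gives
$$\int_0^{t_*}\sum_{B\subset U\text{ at time }t}r(B)\,n(B)\,dt\le|\nu|(U\setminus X).$$
Choose a time at which the sum is at most $|\nu|(U\setminus X)/t_*$, and at which the spheres avoid the vertices of $\nu$ and meet its segments transversally.

In each ball $B\subset U$, replace $\nu$ by the radial segments from the centre that have the same boundary. Their mass is $r(B)n(B)$. The other balls do not meet $V$. The first estimate follows because $\psi_R^{\rm rel}$ is comparable to $|b|$. The second follows from Lemma 3 in each ball and the subadditivity of $\mathbf F^{2/3}$. ∎

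We also need (K6) for disconnected sets.

**Lemma 5.** *Let $\Gamma$ be a finite union of segments, and let $\Gamma^r$ be the union of its components of diameter at least $6r$. In a translated dyadic grid, consider the cubes $Q$ for which $\Gamma^{r_Q}\cap3Q$ does not lie within $\delta r_Q$ of a line. Their side lengths sum to at most $C\delta^{-2}\mathcal H^1(\Gamma)$.*

*Proof.* Start with each component as its own cluster. The weight of a cluster is the largest diameter of an original component in it.

Whenever two original components in different clusters are at distance at most the smaller of their diameters, join them by a shortest segment and merge the clusters. The added length is at most the smaller of the two weights, which is also the decrease in total weight. The final clusters are therefore connected sets of total length at most $2\mathcal H^1(\Gamma)$.

Since $\operatorname{diam}(3Q)<6r_Q$, all components of $\Gamma^{r_Q}$ that meet $3Q$ belong to one cluster. Apply (K6) to each cluster. ∎

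## 4. Local linearization

In Sections 4–6 we consider configurations satisfying (H) and $\sup E_\varepsilon<\infty$. We drop the index $\varepsilon$ from $\mu,\beta,e$. Then
$$\int_\Omega|e|^2\le CL.\tag{5}$$
Define a measure on $\Omega$ by $\sigma=|\mu|+LE_\varepsilon(\cdot)$, adding $\varepsilon^{-2}1_Zdx$ in model (b). Then $m:=1+\sigma(\Omega)=\varepsilon^{-o(1)}$.

All arguments take place in compact subsets of $\Omega$. By (K1) we may therefore change $\mu$ outside $\Omega$ so that $|\mu|(\mathbb R^3)\le Cm$.

Fix $q\in(1,\frac32)$, with $q\le q_0$ in (c) and (d).

**Lemma 6.** *Let $s\in(0,1)$ and $\kappa=\frac15(1-s)(1-\frac1q)$. For small $\varepsilon$, let $B$ be any ball of radius $r\ge\varepsilon^s$ with $2B\subset\Omega$ and $\sigma(2B)\le\varepsilon^{-\kappa}r$. Then there are $R_B\in SO(3)$ and $G\in L^1(B)$ such that*
$$\operatorname{curl}G=R_B^T\mu,\qquad\|G^s-e\|_{L^1(B)}\le\varepsilon^{2\kappa}r^2.$$
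*In (a) and (b), $R_B=I$. In (c) and (d),*
$$\Big(\frac1{|B|}\int_B|\beta-R_B|^q\Big)^{1/q}\le C\varepsilon^{1-\kappa}/r.\tag{6}$$

*Proof.* Put $\alpha=\varepsilon/r$ and $\Lambda=\varepsilon^{-\kappa}$, so that $\alpha\Lambda\to0$. Since $\alpha^{1-1/q}\Lambda^2\le\varepsilon^{3\kappa}$, it suffices to bound the $L^1$ error by $Cr^2\alpha^{1-1/q}\Lambda^2$.

Write $\|\cdot\|$ for the averaged $L^q(B)$ norm. Since $q<3/2$, (K7) shows that a divergence-free measure of mass at most $\Lambda r$ in $B$ has a potential $Y$ with $\|Y\|\le C\Lambda/r$.

*Model (a).* Take $G=\beta+H_\varepsilon\mu$. By (1), the error is at most $C\varepsilon|\mu|(2B)\le Cr^2\alpha\Lambda$.

*Model (b).* Write $\beta=Y+\nabla v$ with $v\in W^{1,1}(B)$. Choose a maximal $2\varepsilon$-separated subset of the points of $\operatorname{supp}\mu$ within distance $\varepsilon$ of $B$. The $\varepsilon$-balls around these points are disjoint and lie in $Z\cap2B$, so there are at most $C\Lambda/\alpha$ points.

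The union $Z'$ of the concentric $3\varepsilon$-balls covers $Z\cap B$. It has perimeter at most $C\alpha\Lambda r^2$ and volume at most $C\alpha^2\Lambda r^3$. The function $v1_{B\setminus Z'}$ lies in $GSBD^q(B)$, jumps only on $\partial Z'$, and has symmetric gradient of norm at most $\|e\|+\|Y\|\le C\Lambda/r$.

Apply (K5) to this function to obtain $v'$, and set $G=Y+\nabla v'$. Then $\|G^s\|\le C\Lambda/r$, and $G^s=e$ outside a set of volume at most $C\alpha\Lambda r^3$. By Hölder's inequality, the error is at most $Cr^2(\alpha\Lambda)^{1-1/q}\Lambda$.

*Models (c) and (d).* The mean of $W(\beta)$ on $B$ is at most $C\alpha^2\Lambda$. Hence $\|D(\beta)\|\le C\alpha\Lambda$. Write $\beta=\varepsilon Y+\nabla v$ and apply (K5) to $v$. This proves (6).

Put $F=R_B^T\beta-I$, so that $\beta^T\beta-I=2F^s+F^TF$. Where $D(\beta)\le1$, the matrix $F$ is bounded and $|F^s-\varepsilon e|\le\frac12|F|^2$. Elsewhere $e=0$ and $|F|\ge1$. Thus $|F^s-\varepsilon e|\le C|F|^q$ everywhere.

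Take $G=F/\varepsilon$ in (d), and $G=F/\varepsilon+R_B^TH_\varepsilon\mu$ in (c). The error is at most $Cr^2(\alpha^{q-1}\Lambda^q+\alpha\Lambda)$. ∎

Every fixed ball with $2B\subset\Omega$ satisfies the hypothesis for small $\varepsilon$. In (c) and (d), estimate (6) and connectedness give a subsequence with $\beta\to R\in SO(3)$ in $L^1_{\rm loc}$. We pass to this subsequence.

**Lemma 7.** *Fix $s,\eta\in(0,1)$ and an open set $\Omega_1\Subset\Omega$. There are sets $O_\varepsilon\subset\Omega_1$ and $\Xi_\varepsilon$, with $|\Omega_1\setminus O_\varepsilon|\to0$ and $\mathcal H^1_\infty(\Xi_\varepsilon)\to0$, such that $\tilde e=e1_{O_\varepsilon}$ satisfies*
$$\int w_R(\tilde e)\le(1+\eta)LE_\varepsilon(\Omega_1).\tag{7}$$
*Moreover, let $Q\not\subset\Xi_\varepsilon$ be a cube of side $r\in[\varepsilon^s,1/L]$ with $3Q\subset\Omega_1$. Then there are a rotation $R_Q$ and a field $G$ on $3Q$ such that, uniformly in $Q$,*
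$$\operatorname{curl}G=R_Q^T\mu,\qquad\|G^s-\tilde e\|_{L^1(3Q)}=o(r^2),\qquad R_Q\to R.$$

*Proof.* Let $\kappa$ be as in Lemma 6 and $r_0=\frac13\operatorname{dist}(\Omega_1,\partial\Omega)$. Let $\Xi_\varepsilon$ be the set of $x\in\Omega_1$ with $\sigma(B_{2\rho}(x))>\varepsilon^{-\kappa}\rho$ for some $\rho\le r_0$. Vitali's covering lemma gives $\mathcal H^1_\infty(\Xi_\varepsilon)\le Cm\varepsilon^\kappa\to0$.

Given $Q$, choose $x\in Q\setminus\Xi_\varepsilon$ and apply Lemma 6 to $B_{4r}(x)\supset3Q$. With $O_\varepsilon=\Omega_1$, this settles (a) and (b).

In (c) and (d), take $O_\varepsilon=\Omega_1\cap\{|\beta-R|\le\delta'\}$. Polar decomposition and Taylor's formula give (7) for a small fixed $\delta'=\delta'(\eta)$.

Compare (6) on concentric balls around $x$, doubling the radius from $4r$ up to $r_0$. This gives $|R_Q-R_{B_{r_0}(x)}|\le C\varepsilon^{1-\kappa-s}$. Since $\beta\to R$ in $L^1_{\rm loc}$, it follows that $R_Q\to R$ uniformly. Finally $|e|\le C/\varepsilon$, so (6) and Chebyshev's inequality give
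$$\|e-\tilde e\|_{L^1(3Q)}\le C_\eta r^2(\varepsilon/r)^{q-1}\varepsilon^{-\kappa q}=o(r^2).\qquad∎$$

## 5. Reduction to a network of bounded length

Let $\Delta$ be the set of oriented triangles, and $\Sigma$ the set of segments, with vertices in $\{0,1\}^3$. For a field $G$, put
$$b_h(x)=\sum_{T\in\Delta}|\mu(x+hT)|,\qquad g_h(x)=\sum_{S\in\Sigma}\int_{x+hS}|G^s|\,d\mathcal H^1.$$
The flux through a triangle of size $nh$ is a sum of $n^2$ fluxes at scale $h$. The next lemma bounds it using only $O(n)$ of them, each with weight $O(n)$. This is a gain once we raise both sides to a power less than one.

**Lemma 8.** *There is a universal $C_0$ and, for each integer $n\ge2$, a set $\mathcal Z_n\subset\{0,\dots,n-1\}^3$ of at most $C_0n$ points with the following property. Suppose $G\in L^1(B)$ and $\operatorname{curl}G=R_B^T\mu$ in a ball $B$, where $R_B\in SO(3)$. Then, for a.e. $x$ with $x+[0,nh]^3\subset B$,*
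$$b_{nh}(x)\le C_0n\sum_{z\in\mathcal Z_n}(b_h+g_h)(x+hz).$$

*Proof.* For a.e. $x$, Stokes' formula holds on all the triangles involved. Normalize $x=0$ and $h=1$. For vertices $u,v$ of a unit cell, let $\xi(u,v)=\int_{[u,v]}G\tau\,d\mathcal H^1$.

Consider any antisymmetric vector-valued function $\xi$ on pairs of vertices of one cell. Suppose that its sums around all triangles vanish, and that $\xi(u,v)\cdot(v-u)=0$ for all $u,v$. The first condition gives $\xi(u,v)=y(v)-y(u)$ for some $y$. Place one vertex at $0$, with $y(0)=0$. The second condition gives $y(u)\cdot v+y(v)\cdot u=0$ for all vertices. Hence $y(v)=Av$ with $A$ skew.

By finite-dimensional linear algebra, each cell $z+[0,1]^3$ therefore has a skew matrix $A_z$ such that, for all its vertices $u,v$,
$$|\xi(u,v)-A_z(v-u)|\le C\rho_z,\qquad\rho_z:=(b_1+g_1)(z).$$
A skew $3\times3$ matrix is determined by its action on two independent vectors. So $|A_z-A_{z'}|\le C(\rho_z+\rho_{z'})$ when the two cells share a face.

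Let $\mathcal Z_n$ index the cells of $[0,n]^3$ that meet $\bigcup_{S\in\Sigma}nS$. There are $O(n)$ of them, and they are connected through faces. Thus a single matrix $A$ satisfies $|A_z-A|\le C\sum_{z'\in\mathcal Z_n}\rho_{z'}$ for all $z\in\mathcal Z_n$.

For $T\in\Delta$, the boundary of $nT$ consists of $3n$ segments $[u,v]$ joining vertices of these cells. The vectors $A(v-u)$ sum to zero. Hence
$$|\mu(nT)|=\Big|\sum\xi(u,v)\Big|\le Cn\sum_{z\in\mathcal Z_n}\rho_z.\qquad∎$$

**Proposition 9.** *Let $s\in(0,1)$ and $\Omega_1\Subset\Omega$. There is a constant $M$ such that, for small $\varepsilon$, there are a polyhedral chain $\nu$, closed in $\Omega_1$, and a measure $P$ with*
$$\mathbf M_{2/3}(\nu)\le M,\qquad\mu-\nu=\operatorname{curl}P\ \text{ in }\Omega_1,\qquad|P|(\mathbb R^3)\le\varepsilon^s/L.$$

*Proof.* Fix $s<s_2<s_1<1$, and take $\kappa$ from Lemma 6 for the exponent $s_1$. Put $d_0=\frac12\operatorname{dist}(\Omega_1,\partial\Omega)$ and
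$$U_r=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>d_0+4r\},\qquad K(r)=r^{-2}\int_{U_r}b_r^{2/3}dx.$$
The function $b_r$ takes values in $\{0\}\cup[1,\infty)$, and $\int b_r\le Cmr^2$ by (3). Thus $K(r)\le Cm$.

We claim that, for $\varepsilon^{s_1}\le r\le\varepsilon^{s_2}$ and $n\ge2$,
$$K(r)\le C_1n^{-1/3}K(r/n)+\frac{C_n}r\int_{\{|e|>c_n/r\}}|e|+C_nm\varepsilon^{\kappa/3},\tag{8}$$
where $C_1$ is universal.

*Step 1: negligible points.* Tile $\mathbb R^3$ by cubes of side $r$. To each cube $Q$ meeting $U_r$, associate the concentric ball $B_Q$ of radius $3r$. It contains $x+[0,r]^3$ for every $x\in Q$. Call $Q$ *heavy* if $\sigma(2B_Q)>\varepsilon^{-\kappa}r$. The heavy cubes have total volume at most $Cm\varepsilon^\kappa r^2$.

Decompose $\mu$ into loops by (K1). Call a loop *short* if its length $\ell$ is at most $\varepsilon^\kappa r$, and *long* otherwise. A short loop lies in a ball of radius $\ell$, and its flux through $x+rT$ vanishes unless $\partial(x+rT)$ meets that ball. This happens for a set of $x$ of volume at most $Cr\ell^2$. The sum of these volumes over all short loops and all $T\in\Delta$ is at most $Cm\varepsilon^\kappa r^2$.

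Let $X$ be the union of these sets and the heavy cubes. By Hölder's inequality,
$$r^{-2}\int_Xb_r^{2/3}\le r^{-2}\Big(\int b_r\Big)^{2/3}|X|^{1/3}\le Cm\varepsilon^{\kappa/3}.$$

Call $Q$ *relevant* if it is not heavy and $B_Q$ meets a long loop. A loop of length $\ell$ meets at most $C(1+\ell/r)$ of the balls. So there are at most $Cm\varepsilon^{-\kappa}/r$ relevant cubes. On $U_r\setminus X$, the function $b_r$ vanishes a.e. outside them.

*Step 2: relevant cubes.* For a relevant $Q$, take $G$ from Lemma 6 on $B_Q$, and let $h=r/n$. Write Lemma 8 as $b_r\le a_1+a_2$, where $a_1$ collects the terms with $b_h$ and $a_2$ those with $g_h$. Then
$$b_r^{2/3}\le(2a_1)^{2/3}+4(a_2-\tfrac14)_+.\tag{9}$$
Indeed, if $b_r>2a_1$, then $1\le b_r\le2a_2$, and so $b_r^{2/3}\le2a_2\le4(a_2-\frac14)$.

For $x\in U_r$ and $z\in\mathcal Z_n$ we have $x+hz\in U_h$. Subadditivity of $t^{2/3}$ gives
$$r^{-2}\int_{U_r}(2a_1)^{2/3}\le r^{-2}(2C_0n)^{2/3}\,C_0n\,h^2K(h)=C_1n^{-1/3}K(h).$$

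For the second term of (9), use
$$|G^s|\le c_n/r+|e|1_{\{|e|>c_n/r\}}+|G^s-e|.$$
Choose $c_n>0$ so small that the term $c_n/r$ contributes at most $\frac14$ to $a_2$. Fubini's theorem and Lemma 6 give
$$\int_Q(a_2-\tfrac14)_+\le C_nr\Big(\int_{B_Q\cap\{|e|>c_n/r\}}|e|+\varepsilon^{2\kappa}r^2\Big).$$
Sum over the relevant cubes and divide by $r^2$. The last term contributes at most $C_nm\varepsilon^\kappa$. This proves (8).

*Step 3: iteration.* Fix $n$ with $C_1n^{-1/3}\le\frac12$. Let $r_i=n^i\varepsilon^{s_1}$, and let $i_0$ be the largest integer with $r_{2i_0}\le\varepsilon^{s_2}$. Then $i_0\ge cL$.

Let $t_i$ be the middle term on the right of (8) at $r=r_i$. By (2) and (5), $\sum t_i\le CL$. Iterating (8) gives
$$K(r_i)\le C2^{-i}m+\sum_{k=1}^i2^{k-i}t_k+o(1)\qquad(i\le2i_0).$$
By (H), $2^{-i_0}m\to0$. So the average of $K(r_i)$ over $i_0<i\le2i_0$ is bounded, and some $\rho\le\varepsilon^{s_2}$ has $K(\rho)\le C$.

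Deform $\mu$ on a randomly translated grid of side $\rho$. Let $\nu$ consist of the edges of $\Pi\mu$ that meet $\overline{\Omega_1}$. Each face is a union of two translated triangles from $\rho\Delta$, so the mean of $\mathbf M_{2/3}(\nu)$ is at most $CK(\rho)$. Together with (4), this gives a translation for which
$$\mathbf M_{2/3}(\nu)\le C,\qquad\mathbf F(\mu-\Pi\mu)\le C\rho m<\varepsilon^s/L.\qquad∎$$

## 6. The sharp lower bound

**Proposition 10.** *Let $V\Subset\Omega_1\Subset\Omega$ be open. There are $\tilde\nu_\varepsilon\in\mathcal M(V)$ such that $\mu_\varepsilon-\tilde\nu_\varepsilon\to0$ in $\mathcal D'(V)$ and*
$$\Psi_R(\tilde\nu_\varepsilon;V)\le E_\varepsilon(\Omega_1)+o(1).$$

*Proof.* Choose an open set $U$ with $V\Subset U\Subset\Omega_1$. Fix, in this order, $s\in(0,1)$, a small $\eta>0$, and a large power of two $\lambda$. Constants $C$ may depend on $s$ but not on $\eta,\lambda,\varepsilon$. The symbol $o(\cdot)$ refers to $\varepsilon\to0$ with the other parameters fixed. Put
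$$r_j=\lambda^{-j},\qquad J=\{j:\varepsilon^s\le r_j\le1/L\},\qquad\delta=L^{-1/4},\qquad a^2=\eta^{-1}\log\lambda.$$
Then $|J|\log\lambda=(s+o(1))L$.

Take $\nu,P$ from Proposition 9 and $\tilde e,\Xi_\varepsilon$ from Lemma 7. Let $\Gamma=\operatorname{supp}\nu$, so that $\mathcal H^1(\Gamma)\le M$. Define $\Gamma^r$ as in Lemma 5, and let $\nu^r=\nu\llcorner\Gamma^r$.

**Step 1: good cubes.** In a translated dyadic grid, let $\mathcal L_j$ be the union of the boundary layers $Q\setminus\operatorname{int}((1-2\eta)Q)$ over the cubes of side $r_j$. By averaging, choose the translation so that
$$\sum_{j\in J}\mathcal H^1(\Gamma\cap\mathcal L_j)\le6\eta M|J|.\tag{10}$$

Let $\mathcal Q_j$ be the cubes of side $r=r_j$ that meet both $\overline U$ and $\Gamma^r$. Each has $\mathcal H^1(\Gamma\cap3Q)\ge r$, so
$$\#\mathcal Q_j\le C/r_j.\tag{11}$$
Let $\nu^Q$ be the part of $\nu$ on the components of diameter less than $6r$ that meet $3Q$. For small $\varepsilon$ these components lie in $\Omega_1$, so each carries a closed chain.

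Call $Q\in\mathcal Q_j$ *good* if all of the following hold, and *bad* otherwise.

- (G1) $\Gamma^r\cap3Q$ lies within $\delta r$ of a line $\ell_Q$.
- (G2) $\mathbf F(\nu^Q)<\delta r^2$.
- (G3) $|P|(3Q)\le\delta r^2$.
- (G4) $\int_{3Q\cap\{|e|>a/r\}}|e|\le ar^2$.
- (G5) $Q\not\subset\Xi_\varepsilon$.

For (G1)–(G4) we bound the sum, over all $j\in J$, of the sides of the cubes that fail the condition.

For (G1), Lemma 5 gives $C\delta^{-2}=o(|J|)$.

For (G2), let the components of $\Gamma$ have diameters $d_i$ and $\mathbf M_{2/3}$-masses $M_i$. If (G2) fails, Lemma 3 gives
$$r\le C\delta^{-2/3}\sum_i(d_i/r)^{1/3}M_i,$$
summed over the components of $\nu^Q$. A component occurs for boundedly many cubes at each scale, and only at scales $r>d_i/6$. Summing the geometric series gives $C\delta^{-2/3}M=o(|J|)$.

For (G3), the sum at each scale is at most $C|P|(\mathbb R^3)/(\delta r)=o(1)$.

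For (G4), estimates (2) and (5) give $Ca^{-2}L\le C\eta|J|$.

Finally, the union of the cubes failing (G5) has content $o(1)$. If $\mathrm{Bad}_j$ is the union of the bad cubes in $\mathcal Q_j$, we conclude that for small $\varepsilon$
$$\sum_{j\in J}\mathcal H^1_\infty(\mathrm{Bad}_j)\le C\eta|J|.\tag{12}$$

**Step 2: straightening.** For a good cube, let $I_Q=\ell_Q\cap(1-\eta)Q$ and let $t_Q$ be the direction of $\ell_Q$. Call $Q$ *active* if $|I_Q|\ge\eta r$.

For an active cube, consider the discs of radius $2\delta r$ orthogonal to $\ell_Q$ and centred on $\ell_Q\cap Q$. By (G1) and closedness, $\nu^r$ has the same flux $b_Q\in\mathcal B$ through almost all of them. The coarea formula gives $|b_Q|^{2/3}|I_Q|\le\mathbf M_{2/3}(\nu\llcorner Q)$.

Choose two transversal discs centred on $I_Q$, one within $\eta r/4$ of each endpoint, on which
$$\sum|\theta|^{2/3}\le\frac4{\eta r}\mathbf M_{2/3}(\nu\llcorner Q).$$
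Between them, replace $\nu^r$ by the axis with multiplicity $b_Q$. Reconnect the crossing points to the axis by radial segments in the two discs. This preserves closedness. Since $\delta\ll\eta$, the new segments have $\mathbf M_{2/3}$-mass at most $C\mathbf M_{2/3}(\nu\llcorner Q)$.

Let $\nu_j$ be the result of doing this in all active cubes of $\mathcal Q_j$. Then $\mathbf M_{2/3}(\nu_j)\le C$. In $U$, the difference $\nu-\nu_j$ is a sum of closed chains of diameter at most $6r_j$ and total $\mathbf M_{2/3}$-mass at most $C$. By Lemma 3,
$$\mu-\nu_j=\operatorname{curl}P_j\ \text{ in }U,\qquad|P_j|(\mathbb R^3)\le|P|(\mathbb R^3)+Cr_j^{1/2}=o(1).\tag{13}$$

Subtract the axial segments from $\nu_j$, and let $X_j$ be the intersection of the support of the remainder with $\overline U$. This compact set is covered by:

- $\mathrm{Bad}_j$;
- $\Gamma\cap\mathcal L_j$;
- the balls of radius $2\eta r_j$ around the endpoints of the nonempty segments $I_Q$.

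Indeed, in a good cube every point of $\Gamma^r\cap(1-2\eta)Q$ projects onto $I_Q$ and is within $\delta r$ of it. By (10)–(12),
$$\sum_{j\in J}\mathcal H^1_\infty(X_j)\le C\eta|J|.\tag{14}$$
By construction,
$$\Psi_R(\nu_j;U\setminus X_j)\le S_j:=\sum_{Q\in\mathcal Q_j\text{ active}}\psi_R(b_Q,t_Q)|I_Q|.\tag{15}$$

**Step 3: energy at one scale.** Fix a smooth even probability density $\phi$ supported in $B_{1/2}$ with $0\le\hat\phi\le1$; a convolution square will do. Put
$$f_j=\tilde e*(\phi_{r_{j+1}}-\phi_{r_j}).$$
We claim that every active $Q\in\mathcal Q_j$ satisfies
$$\int_Qw_R(f_j)\ge(1-C\eta)\,\psi_R(b_Q,t_Q)|I_Q|\log\lambda.\tag{16}$$
We may assume $b_Q\ne0$, so that $\psi_R(b_Q,t_Q)\ge c$.

Take $G,R_Q$ from Lemma 7. By (G2), choose $P^Q$ of mass at most $\delta r^2$ with $\operatorname{curl}P^Q=\nu^Q$. By (G3), the measure $G'=G-R_Q^T(P+P^Q)$ satisfies, in the interior of $3Q$,
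$$\operatorname{curl}G'=R_Q^T\nu^r,\qquad|(G')^s-\tilde e|(3Q)=o(r^2).$$

Let $T\subset Q$ be the hollow cylinder with axis $I_Q$ and radii $r/\lambda$ and $\eta^2r$. By (G1), for small $\varepsilon$ the smooth field $H=G'*\phi_{r/\lambda}$ is curl-free in $T$ and has circulation $R_Q^Tb_Q$.

Choose $\lambda$ so large that (K4) applies and $\log(\eta^2\lambda)\ge(1-\eta)\log\lambda$. Since $R_Q\to R$ and $\psi_R$ is a uniformly positive quadratic form in $b$,
$$\int_Tw_R(H)\ge(1-C\eta)\,\psi_R(b_Q,t_Q)|I_Q|\log\lambda.\tag{17}$$

Now decompose
$$H^s=f_j+\tilde e*\phi_r+((G')^s-\tilde e)*\phi_{r/\lambda}.$$
By (G4), $|\tilde e*\phi_r|\le Ca/r$ on $Q$. The squared $L^2(T)$ norm of the second term is therefore at most
$$Ca^2\eta^4|I_Q|=C\eta^3|I_Q|\log\lambda.$$
That of the third is at most $C(\lambda/r)^3o(r^4)=o(|I_Q|)$. The triangle inequality and (17) give (16).

**Step 4: summing over scales.** We have $1-\hat\phi(\xi)\le C|\xi|$ and $\hat\phi(\xi)\le C/|\xi|$. For $\xi\ne0$, exactly one $j\in\mathbb Z$ has $r_j|\xi|\in[\lambda^{-1/2},\lambda^{1/2})$. Hence the sequence $x_j=\hat\phi(r_j\xi)\in[0,1]$ is within $C\lambda^{-1/2}$ in $\ell^1$ of a monotone sequence $(\dots,0,x,1,\dots)$. It follows that
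$$\sum_j(x_{j+1}-x_j)^2\le\sum_j|x_{j+1}-x_j|\le1+C\lambda^{-1/2}.$$
For large $\lambda$, Plancherel's theorem gives $\sum_j\int w_R(f_j)\le(1+\eta)\int w_R(\tilde e)$. With (16) and (7), we obtain
$$\frac1{|J|}\sum_{j\in J}S_j\le\frac{1+C\eta}s\,E_\varepsilon(\Omega_1).\tag{18}$$

**Step 5: choosing a scale.** By (14), at least $(1-C\sqrt\eta)|J|$ indices have $\mathcal H^1_\infty(X_j)<\sqrt\eta$. By (18), one of them has
$$S_j\le s^{-1}(1+C\sqrt\eta)E_\varepsilon(\Omega_1).$$
Apply Lemma 4 to this $\nu_j$ and $X_j$, with $\omega=\sqrt\eta$. By (13) and (15), for small $\varepsilon$ we obtain $\tilde\nu\in\mathcal M(V)$ with
$$\Psi_R(\tilde\nu;V)\le\frac1s\Big(1+\frac C{|\log\eta|}\Big)E_\varepsilon(\Omega_1).$$
Moreover $\mu-\tilde\nu=\operatorname{curl}\tilde P$ in $V$, with $|\tilde P|(\mathbb R^3)\le C\eta^{1/8}$.

We may take $s$ arbitrarily close to $1$ and then $\eta$ arbitrarily small. A diagonal choice proves the proposition. ∎

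## 7. Proof of Theorem 1

**Compactness.** The rotation $R$ was obtained in Section 4. Apply Proposition 10 and (K1) on Lipschitz sets $V$ exhausting $\Omega$. Along a subsequence, $\mu_\varepsilon\to\mu$ in $\mathcal D'(\Omega)$. On each $V$ the limit is a closed chain with $\Psi_R(\mu;V)\le\sup E_\varepsilon$. Thus $\mu\in\mathcal M(\Omega)$.

By (5), we may assume $L^{-1/2}e_\varepsilon\rightharpoonup e_0$ in $L^2$. On a fixed small ball, Lemma 6 gives fields $G_\varepsilon$ with
$$L^{-1/2}G_\varepsilon^s\to e_0,\qquad L^{-1/2}\operatorname{curl}G_\varepsilon\to0\qquad\text{in }\mathcal D'.$$
The tensor $\operatorname{curl}((\operatorname{curl}G^s)^T)$ is the symmetric part of $\operatorname{curl}((\operatorname{curl}G)^T)$. So $e_0$ satisfies Saint-Venant's condition $\operatorname{curl}((\operatorname{curl}e_0)^T)=0$. On a simply connected Lipschitz domain, this implies $e_0=(\nabla u)^s$ for some $u\in H^1$ [3].

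**Lower bound.** We may assume that $E_\varepsilon$ converges to a finite limit and that the measures $E_\varepsilon(\cdot)$ converge weakly-$*$ in $\Omega$ to a measure $\mathsf E$.

For Lipschitz $V\Subset\Omega_1\Subset\Omega$, Proposition 10 and (K1) give $\Psi_R(\mu;V)\le\mathsf E(\overline{\Omega_1})$. Hence $\mathsf E\ge\Psi_R(\mu;\cdot)$ as measures.

In Lemma 7, $L^{-1/2}\tilde e\rightharpoonup(\nabla u)^s$ in $L^2(\Omega_1)$. By (7), convexity and the arbitrariness of $\eta$, we get $\mathsf E\ge w_R(\nabla u)\,dx$.

These two lower bounds are mutually singular, so $\mathsf E$ dominates their sum. Since $\mathsf E(\Omega)\le\lim E_\varepsilon$, part 2 follows.

**Upper bound.** We follow the standard construction. By (K2), density and a diagonal argument, it suffices to treat smooth $u$ and polyhedral $\mu\in\mathcal M(\mathbb R^3)$, with $\Psi_R$ replaced by
$$S=\int_{\gamma\cap\overline\Omega}\psi_R\,d\mathcal H^1.$$
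We take $\mu_\varepsilon=\mu$. Then $\limsup m_\varepsilon\le CS$, so the diagonal sequence has bounded $m_\varepsilon$.

Let $G=\mathsf N*(R^T\mu)$ and $d=\operatorname{dist}(\cdot,\gamma)$. By (K3), $|G|\le C/d$ and $|\nabla G|\le C/d^2$. Near a segment and away from the vertices, $G$ differs from the straight-dislocation field by a bounded function. Balls of radius $\delta$ around the vertices contribute $O(\delta|\log\rho|)$ to $\int_{\{d>\rho\}}|G|^2$. Letting $\rho\to0$ and then $\delta\to0$ gives
$$\int_{\Omega\cap\{d>\rho\}}w_R(G)\le(S+o(1))|\log\rho|.\tag{19}$$
Also,
$$|G*\varphi_\rho|\le\frac C{\rho+d},\qquad|G*\varphi_\rho-G|\le\frac{C\rho}{d^2}\ \text{ where }d>4\rho.\tag{20}$$

Let $G_\varepsilon=G*\varphi_\varepsilon$ in (a), (c), and $G_\varepsilon=G$ in (b), (d). Put $F_\varepsilon=\sqrt L\,\nabla u+G_\varepsilon$. Take $\beta_\varepsilon=F_\varepsilon$ in (a), (b), and $\beta_\varepsilon=R(I+\varepsilon F_\varepsilon)$ in (c), (d).

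The region $\{d\le\varepsilon L\}$ contributes $O(L^{-1}\log L)$ to the energy; in (d) this uses $q_0<2$. Outside that region $\varepsilon|F_\varepsilon|\le C/L$, so Taylor's formula applies uniformly. The cross term between $\nabla u$ and $G_\varepsilon$ contributes $O(L^{-1/2})$, because $G_\varepsilon$ is bounded in $L^1(\Omega)$. By (19) and (20),
$$\limsup E_\varepsilon\le\int_\Omega w_R(\nabla u)+S.$$
Finally, $L^{-1/2}e_\varepsilon$ is bounded in $L^2$ and converges a.e. to $(\nabla u)^s$, hence also weakly. In (c) and (d), $\beta_\varepsilon\to R$ in $L^1$. Together with part 2, this proves part 3. ∎

## 8. Proof of Theorem 2

We widen the core to radius $\rho=\varepsilon^{1-a}$ by adding loops much smaller than $\varepsilon$. By (K2) and a diagonal argument, we may take $\mu$ polyhedral, with $G,d,S$ as above and $R=I$.

Let $P=-H_\rho\mu$. By (1), $P$ is supported in $\{d\le\rho\}$ and
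$$\operatorname{curl}P=\mu*\varphi_\rho-\mu,\qquad\|P\|_1\le C\rho,\qquad|P|\le C/d.$$
Using a basis of $\mathcal B$, write $P$ as a sum of at most 18 terms $p(x)\,b\otimes v$. Here $0\le p\le C|P|$, the vector $b$ is a signed basis vector, and $v$ is a coordinate vector.

For each nonzero term, choose $n=\lceil\rho^2\varepsilon^{-3}\rceil$ independent points with density $p/\|p\|_1$. Centre at each point a square normal to $v$, of side
$$\ell=(\|p\|_1/n)^{1/2}\le C\varepsilon^{1+a/2}.$$
Let $P'$ be the sum of the measures $b\otimes v\,\mathcal H^2$ on all these squares. Then $\operatorname{curl}P'\in\mathcal M(\mathbb R^3)$, and
$$|P'|(\mathbb R^3)\le C\rho,\qquad|\operatorname{curl}P'|(\mathbb R^3)\le Cn\varepsilon^{1+a/2}\le C\varepsilon^{-3a/2}.$$

By independence,
$$\mathbb E\|(P'-\mathbb EP')*\varphi_\varepsilon\|_2^2\le Cn(\rho/n)^2\varepsilon^{-3}\le C.$$
Each term of $\mathbb EP'$ is an average of translates, by at most $\ell$, of the corresponding term of $P$. Thus
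$$\|(\mathbb EP'-P)*\varphi_\varepsilon\|_2\le C\varepsilon^{1+a/2}\big\||P|*|\nabla\varphi_\varepsilon|\big\|_2\le C\varepsilon^{a/2}\sqrt L.$$
Fix a realization for which $N_\varepsilon=(P'-P)*\varphi_\varepsilon$ satisfies $\|N_\varepsilon\|_2\le C$. Set
$$\mu_\varepsilon=\mu+\operatorname{curl}P',\qquad F_\varepsilon=G*\varphi_\rho*\varphi_\varepsilon+N_\varepsilon.$$
Then $\operatorname{curl}F_\varepsilon=\mu_\varepsilon*\varphi_\varepsilon$ and $\mathbf F(\mu_\varepsilon-\mu)\to0$. For small $\varepsilon$ we have $m_\varepsilon\le\varepsilon^{-2a}$.

The bounds (20) also hold for the kernel $\varphi_\rho*\varphi_\varepsilon$. With (19), they give
$$\limsup L^{-1}\int_\Omega w_I(F_\varepsilon)\le(1-a)S,\qquad L^{-1/2}F_\varepsilon\rightharpoonup0\ \text{ in }L^2(\Omega).$$
In (a), take $\beta_\varepsilon=F_\varepsilon$.

In (c), take $\beta_\varepsilon=I+\varepsilon F_\varepsilon$. For a small fixed $\delta$, use Taylor's formula where $\varepsilon|F_\varepsilon|\le\delta$. Elsewhere $|F_\varepsilon|\le2|N_\varepsilon|$ for small $\varepsilon$, because $\varepsilon|F_\varepsilon-N_\varepsilon|\le C\varepsilon^a$. That region contributes $O(1/L)$. Letting $\delta\to0$ gives the same energy bound. Since $|e_\varepsilon|\le C|F_\varepsilon|$ and $F_\varepsilon$ is bounded in $L^1(\Omega)$, the configurations converge to $(\mu,0,I)$. ∎
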